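\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\sig}{\mathrm{sig}}
\newcommand{\half}{\tfrac12}
\newcommand{\pair}[1]{\langle #1\rangle}
\renewcommand{\Re}{\mathrm{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Nonnegativity of Exterior Cube $L$-values]{Nonnegativity of Central Exterior Cube $L$-values via Signature Characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

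\begin{abstract}
The generalized Riemann hypothesis predicts that an entire self-dual $L$-function is nonnegative at its center. In 2003 Lapid and Rallis proved this for standard $L$-functions of symplectic type. In this paper, we prove that $L(\frac12,\pi,\wedge^3)\geq 0$ for every cuspidal automorphic representation $\pi$ of $\PGL(6)$ over a number field. We obtain the same conclusion for three further $L$-functions, of degrees $14$, $32$ and $56$, for generic representations that are tempered at one unramified place.
\end{abstract}

\maketitle

\section{Introduction}

For $\PGL(2)$, the nonnegativity of central $L$-values goes back to the period formulas of Waldspurger, Kohnen and Zagier (\cite{KZ81}), and Katok and Sarnak (\cite{KS93}). It was proved for all cuspidal representations by Guo (\cite{G96}). In higher rank, Lapid and Rallis (\cite{LR03}) proved it for standard $L$-functions of symplectic type, and Lapid (\cite{L03}) proved it for the product of a symplectic and an orthogonal representation.

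The method of \cite{LR03} needs no period formula. The central value occurs in the residue of a global intertwining operator, and this residue is positive semi-definite because it computes the norm of a residual Eisenstein series. It then remains to determine the signs of certain local Hermitian forms. In \cite{LR03} and \cite{L03}, this is done with the representation theory of classical groups.

We are concerned here with four symplectic $L$-functions that come from exceptional groups. The main one is the exterior cube $L$-function of $\GL(6)$, whose central value is the subject of the period conjecture of Ginzburg and Rallis (\cite{GR00}). As far as we know, the sign of this value has not been determined before. If all local components are tempered, the argument of \cite{LR03} carries over with little change. Without the Ramanujan conjecture, there are two difficulties. First, the local induced representations may reduce between $s=0$ and $s=\frac12$, so the local signs do not follow by continuity. Second, the residue involves the quotient $L(\frac12)/L(\frac32)$, and the Euler product is not known to converge absolutely at $\frac32$.

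We overcome the first difficulty by means of Vogan's signature characters (\cite{V84}), which Barbasch and Moy adapted to $p$-adic groups (\cite{BM89}). For the second, we show that a real zero in $[\frac32,\infty)$ would force all Dirichlet coefficients of the partial exterior cube $L$-function to be nonnegative. We now describe the setting and the results.

\subsection{Four maximal parabolic subgroups}
Let $F$ be a number field with ring of adeles $\BA$. Let $G$ be a pinned split adjoint group over $F$ of type $F_4$, $E_6$, $E_7$ or $E_8$. Let $\theta^\vee$ be the highest coroot and $\theta$ the corresponding root. Let $P=MN$ be the standard maximal parabolic subgroup whose Levi subgroup is the centralizer of $\theta^\vee$. Then $\theta$ extends to a character of $M$, and the center $Z_M$ is a one-dimensional split torus. Put $H=M/Z_M$. The dual group $\widehat H$ acts on the Lie algebra dual to $N$ by $r\oplus\mathbf 1$, where $r$ is the following symplectic representation.
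$$
\begin{array}{c|c|c|l}
G&H&\widehat H&r\\ \hline
F_4&\mathrm{SO}_7&\mathrm{Sp}_6(\BC)&\text{primitive part of $\wedge^3$, of degree }14\\
E_6&\PGL_6&\SL_6(\BC)&\wedge^3,\text{ of degree }20\\
E_7&\mathrm{PGSO}_{12}&\mathrm{Spin}_{12}(\BC)&\text{half-spin, of degree }32\\
E_8&E_7^{\mathrm{ad}}&E_7^{\mathrm{sc}}(\BC)&\text{standard, of degree }56
\end{array}
$$

Let $\pi=\otimes_v\pi_v$ be an irreducible globally generic cuspidal automorphic representation of $H(\BA)$. We write $L(s,\pi,r)=\prod_vL(s,\pi_v,r)$ for the complete $L$-function, with the local factors of Shahidi (\cite{Sh90}) at all places. It is meromorphic and satisfies the functional equation relating $s$ and $1-s$. Let $\xi(s)=\prod_v\zeta_v(s)$ be the complete zeta function of $F$, and put
$$
D_v(s)=L(1+s,\pi_v,r)\,\zeta_v(1+2s),\qquad D(s)=L(1+s,\pi,r)\,\xi(1+2s).
$$
A superscript $S$ indicates that the factors at the places in $S$ are omitted.

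\subsection{The normalized intertwining operators}
Let $w\in G(F)$ be the Tits representative of the reflection in $\theta$. It conjugates $N$ to its opposite. The reflection fixes the simple roots of $M$, so $w$ fixes their root vectors. Hence $w$ acts trivially on $H$, and $w^2$ is an element of finite order in $Z_M$.

Put $I(s,\pi_v)=\Ind_{P(F_v)}^{G(F_v)}(\pi_v\otimes|\theta|_v^s)$. Fix a nontrivial character $\psi$ of $F\backslash\BA$, use the self-dual measures, and denote also by $\psi$ the generic characters defined by the pinning. Let $\lambda_{\pi_v}$ be a Whittaker functional on $\pi_v$. Define, by analytic continuation,
$$
A_v(s)f(g)=\int_{N(F_v)}f(w^{-1}ng)\,dn,\qquad
\lambda_v(s)f=\int_{N(F_v)}\lambda_{\pi_v}(f(w^{-1}n))\psi_v^{-1}(n)\,dn .
$$
The operator $A_v(s)$ maps $I(s,\pi_v)$ to $I(-s,\pi_v)$. The functional $\lambda_v(s)$ is entire, and nonzero for every $s$. Shahidi's local coefficient (\cite{Sh81}) is defined by $\lambda_v(s)=C_v(s)\,\lambda_v(-s)\circ A_v(s)$. We put
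\begin{equation}\label{defR}
R_v(s)=\frac{D_v(s)}{D_v(-s)}\,C_v(s)A_v(s).
\end{equation}
We realize all the $I(s,\pi_v)$ on one space of functions on a maximal compact subgroup $K_v$. This space carries the inner product $\pair{f,f'}=\int_{K_v}(f(k),f'(k))_{\pi_v}\,dk$.

\begin{prop}\label{local}
Let $\pi_v$ be any irreducible generic unitary representation of $H(F_v)$, and let $s_0$ be real. If $R_v(s)$ is holomorphic at $s_0$, then $\pair{R_v(s_0)f,f}>0$ for some $K_v$-finite $f$. In particular, $R_v(s)$ never vanishes at a real point.
\end{prop}

\subsection{The central values}
The main result of this paper is the following.

\begin{thm}\label{main}
Let $\pi$ be an irreducible globally generic cuspidal automorphic representation of $H(\BA)$.
\begin{enumerate}
\item Every pole of $D(-s)/D(s)$ on the positive real axis is simple and has positive residue.
\item If $\pi_v$ is unramified and tempered at one finite place $v$, then $L(s,\pi,r)$ is holomorphic at $s=\frac12$, and $L(\frac12,\pi,r)\geq0$.
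\item For every irreducible cuspidal automorphic representation $\pi$ of $\PGL_6(\BA)$, the function $L(s,\pi,\wedge^3)$ is holomorphic at $s=\frac12$, and
$$L(\half,\pi,\wedge^3)\geq0 .$$
\end{enumerate}
In the situations of Parts (2) and (3), the $L$-function is moreover finite and positive for all real $s\geq\frac32$.
\end{thm}

Part (3) is unconditional. For the other three groups we are not able to remove the hypothesis at one place in Part (2). The last assertion shows that the condition $L(\frac32,\pi,\wedge^3)\neq0$, which appears in the work of Pollack, Wan and Zydor on the Ginzburg--Rallis period (\cite{PWZ19}), always holds.

Proposition \ref{local} is proved in Section 2. In Section 3 we combine it with the global argument of \cite{LR03} to obtain Part (1). We then derive an inequality at the unramified places from the existence of a pole, which gives Part (2). Part (3) is proved in Section 4.

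\section{On Signatures of the Local Operators}

In this section $k=F_v$, and we drop the subscript $v$. Representations have finite length. When $k$ is archimedean they are Harish-Chandra modules, and Whittaker functionals are taken on their smooth globalizations.

In the unramified case, Proposition \ref{local} holds because $R(s)$ fixes the spherical vector. In general we replace this vector by a linear combination of types of compact subgroups, and we follow the resulting signature along a path that starts at a tempered representation.

\subsection{A substitute for the lowest $K$-type}\label{sec:m}
Let $\mathcal G$ be $G(k)$ or $H(k)$. All its Levi subgroups have connected center, so genericity does not depend on the choice of a generic character. For an irreducible tempered representation $\tau$ of a Levi subgroup $L$ and $\nu\in X^*(L)\otimes\BR$, let $I(\tau,\nu)$ denote the representation induced from the twist of $\tau$ by $\nu$.

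For an irreducible representation $V$ of a Levi subgroup, let $e(V)$ be the real part of its infinitesimal character. For non-archimedean $k$, this means the real exponent of its cuspidal support. Fix a Euclidean norm invariant under the Weyl group. If $V$ is the Langlands quotient of a standard module $I(\tau,\nu)$, we call $h(V)=\|e(\tau)\|^2$ the \emph{height} of $V$. Since $e(\tau)$ is orthogonal to $\nu$, we have $\|e(V)\|^2=h(V)+\|\nu\|^2$. We use the following facts.
\begin{itemize}
\item[(a)] The other constituents of this standard module have height greater than $h(V)$. Indeed, they have the same infinitesimal character and a strictly shorter Langlands exponent (\cite[IV.4.13, XI.2.13]{BW00}).
\item[(b)] For arbitrary real $\nu$, let $L_\nu\supset L$ be the centralizer of $\nu$. In the Grothendieck group, $I(\tau,\nu)$ is the sum of the standard modules $I(\tau',\nu)$, where $\tau'$ runs over the summands of $\Ind_L^{L_\nu}\tau$. All these $\tau'$ have height $h(\tau)$. By the heredity of Whittaker models, exactly one is generic if $\tau$ is generic, and none is generic otherwise.
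\item[(c)] Only finitely many heights occur below a given bound. For non-archimedean $k$ we fix a Bernstein component here, and the assertion follows from the finiteness of discrete series up to unramified twist.
\end{itemize}

Fix an irreducible generic tempered representation $\tau_0$ of a Levi subgroup, and put $h_0=h(\tau_0)$. The standard modules form a basis of the Grothendieck group of $\mathcal G$. Define a linear form $m$ on this basis by
$$
m(I(\tau,\nu))=
\begin{cases}1,&\text{if $\tau$ is generic and $h(\tau)=h_0$},\\ 0,&\text{otherwise}.\end{cases}
$$
For non-archimedean $k$, we use this formula on the Bernstein component of $I(\tau_0,0)$ and put $m=0$ on the other components. By (b), the formula holds for all real $\nu$, dominant or not. It is also insensitive to unitary unramified twists of $\tau$.

Call a representation \emph{high} if all its constituents have height at least $h_0$. By (a) and (b), $I(\tau_0,\nu)$ is high for every $\nu$. By (a) and descending induction, $m$ vanishes on irreducible representations of height greater than $h_0$. Hence $m$ takes the same value, $0$ or $1$, on a high irreducible representation and on its standard module.

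\begin{lem}\label{types}
There are finitely many compact subgroups $K_i\subset\mathcal G$, irreducible representations $\rho_i$ of $K_i$, and constants $c_i\in\BC$ such that
$$
m(V)=\sum_ic_i\dim\Hom_{K_i}(\rho_i,V)\qquad\text{for all }V.
$$
The $K_i$ are open if $k$ is non-archimedean, and are all equal to the maximal compact subgroup $K$ otherwise.
\end{lem}

\begin{proof}
Let $k$ be archimedean. Setting the continuous parameter to zero shows that a standard module is isomorphic, as a $K$-module, to a sum of irreducible tempered representations with real infinitesimal character. This operation preserves $m$, by (b). By \cite{V07}, taking the lowest $K$-type is a bijection from these tempered representations to $\widehat K$, and the lowest $K$-type has multiplicity one. So the matrix of their $K$-multiplicities is unitriangular, and the coefficient of each of them in $V|_K$ is a finite combination of $K$-multiplicities of $V$. Finally, $m(V)$ is the sum of the coefficients of the generic ones of height $h_0$, which are finite in number.

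Let $k$ be non-archimedean. The assertion is a case of the abstract Selberg principle (see \cite{D00}), and we recall the argument. For every representation $\sigma$ of a Levi subgroup $L$, the number $m(\Ind(\sigma\otimes\chi))$ does not depend on the unramified character $\chi$. By the trace Paley--Wiener theorem (\cite{BDK86}), $m(V)=\tr\,V(\phi)$ for some $\phi\in C_c^\infty(\mathcal G)$.

Let $L^1$ be the common kernel of the unramified characters of $L$. The part of the constant term of $\phi$ supported outside $L^1$ has trace zero in every $\sigma$. So its regular orbital integrals vanish (\cite{Ka86}). A non-compact regular semisimple element is elliptic in some $L$ and lies outside $L^1$. Hence the orbital integrals of $\phi$ vanish at all such elements. By the Weyl integration formula, we may replace $\phi$ by its restriction to the set of compact elements, which is closed and is a union of compact open subgroups. Then $\phi$ is a finite sum of functions supported on such subgroups $K_i$. Average each summand under conjugation by $K_i$ and expand it in irreducible characters.
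\end{proof}

\subsection{Deformation of Hermitian forms}
An invariant Hermitian form $B$ on $V$ induces a form on each $\Hom_{K_i}(\rho_i,V)$, say with $p_i$ positive and $q_i$ negative eigenvalues. Put
$$\sig(B)=\sum_ic_i(p_i-q_i).$$
Thus $\sig(B)=m(V)$ if $B$ is positive definite, and $\sig(B)=-m(V)$ if $B$ is negative definite.

Let $V_x$ and $V_x'$ be induced representations whose exponents are affine functions of a real variable $x$. Let $T(x):V_x\to V'_x$ be a meromorphic family of intertwining operators, invertible for generic $x$. At a point $x_0$, let $V^{\geq j}$ consist of the values $f(x_0)$ of the holomorphic sections $f$ for which $T(x)f(x)$ has order at least $j$. This is the Jantzen filtration of $V_{x_0}$, with layers $V^j=V^{\geq j}/V^{\geq j+1}$. Define
\begin{equation}\label{ord}
\ord^m_{x_0}T=\sum_jj\,m(V^j)=\sum_ic_i\,\ord_{x_0}\det\big(T(x)\,|\,\Hom_{K_i}(\rho_i,V_x)\big).
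\end{equation}
The second equality follows from Lemma \ref{types} and the theory of elementary divisors. It shows that $\ord^m$ is additive under composition.

A meromorphic family $B_x$ of generically nondegenerate invariant Hermitian forms is such an operator, with values in the Hermitian dual. In that case each layer $V^j$ carries a nondegenerate invariant form $b_j$. By \cite[\S3]{V84}, applied to the finite-dimensional spaces $\Hom_{K_i}(\rho_i,V_x)$, we have for small $\epsilon>0$
\begin{equation}\label{jump}
\sig(B_{x_0\pm\epsilon})=\sum_j(\pm1)^j\,\sig(b_j).
\end{equation}

We also recall the description of invariant forms due to Knapp and Zuckerman (\cite{KZ77}; see \cite{BM89} for $p$-adic groups). Suppose that the Langlands quotient of $I(\tau,\nu)$ is Hermitian. Then some Weyl element $u$ fixes $\tau$ and sends $\nu$ to $-\nu$. The intertwining operator for $u$ defines a meromorphic family of invariant Hermitian forms on $I(\tau,t\nu)$. For $t>0$ this family is holomorphic, and its radical is the maximal proper submodule. We call it the \emph{standard family}.

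\begin{lem}\label{zero}
Let $B$ be a nondegenerate invariant Hermitian form on a high representation $V$. If $m(V)=0$, then $\sig(B)=0$.
\end{lem}

\begin{proof}
Every constituent of $V$ has $m=0$. An irreducible submodule $W$ is either an orthogonal summand or isotropic. In the latter case the form on $W^\perp/W$ has the same signature as $B$. So it suffices to treat irreducible $V$. If $V$ is tempered, then $B$ is definite and the assertion is clear.

In general, we argue by descending induction on the height, among the representations with $\|e\|$ below a fixed bound and in a fixed Bernstein component. This is legitimate by (c). Let $V$ be the Langlands quotient of $I(\tau,\nu)$, and let $B_t$ be the standard family, scaled so that $B_1$ induces $B$. At any $t_0\in(0,1]$, the layers with $j>0$ have constituents of height greater than $h(V)$. By induction they contribute nothing to \eqref{jump}. So $\sig(B_t)$ is constant on $(0,1]$. At $t_0=0$, all constituents of all layers are tempered and have $m=0$. Hence this constant is zero, by \eqref{jump}.
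\end{proof}

\begin{lem}\label{constant}
Let $B_x$ be a family of forms as above on $V_x=I(\tau_0,\nu(x))$, and assume that $\ord^m_{x_0}B=0$. Then $m(V^0)=1$, and $\sig(B_x)=\sig(b_0)$ for all $x\neq x_0$ close to $x_0$.
\end{lem}

\begin{proof}
The representation $V_{x_0}$ is high and $m(V_{x_0})=1$. So one layer has $m=1$ and the others have $m=0$. By \eqref{ord} this layer is $V^0$. Now apply Lemma \ref{zero} and \eqref{jump}.
\end{proof}

\subsection{Proof of Proposition \ref{local}}
A generic irreducible representation is equal to its standard module (\cite{V78}, \cite{HM07}, \cite{HO13}). Write $\pi=I(\tau,\nu)$, with $\tau$ generic and tempered, and put $\pi_t=I(\tau,t\nu)$. We take $\tau_0=\tau$ in \S\ref{sec:m}, both for $H(k)$ and, after inflation, for $G(k)$. Let $L\subset M$ be the Levi subgroup of $G$ that carries $\tau$. Then
$$I(s,\pi_t)=I(\tau,t\nu+s\theta).$$

\medskip\noindent\emph{Step 1: the operators of rank one.}
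For a reduced root $\beta$ of the center of $L$, let $J_\beta(x)$ be the corresponding intertwining operator of relative rank one, in Shahidi's coordinate $x$. Let $r_{\beta,j}$ be the associated representations of $\widehat L$, and put
$$
L_\beta(x,y)=\prod_jL(y+jx,\tau,r_{\beta,j}),\qquad
R_\beta(x)=\frac{L_\beta(x,1)}{L_\beta(x,0)}\,J_\beta(x).
$$
By \cite{Sh85} and \cite{Sh90}, the following hold up to exponential factors. The local coefficient of $J_\beta(x)$ is $L_{-\beta}(-x,1)/L_\beta(x,0)$. The inverse of $R_\beta(x)$ is $R_{-\beta}(-x)$. The operator $R_\beta(x)$ is unitary on the imaginary axis. In addition, $L(s,\tau,r_{\beta,j})$ has no pole for $\Re(s)>0$ (\cite{HO13} in the $p$-adic case).

We claim that the operator induced from $R_\beta(x)$ has $\ord^m=0$ at every real $x$. For $x>0$ it is holomorphic, and its kernel is induced from the maximal proper submodule of a standard module. By (a) and (b), all constituents of this kernel have height greater than $h_0$, so the claim follows from \eqref{ord}. For $x<0$ we pass to the inverse. At $x=0$ the operator is holomorphic and invertible.

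\medskip\noindent\emph{Step 2: a family of operators in two variables.}
Let $\beta$ run over the reduced roots in $N$, and let $x_\beta$ be the coordinate of $t\nu+s\theta$ attached to $\beta$. Put
$$D_t(s)=\prod_\beta L_\beta(x_\beta,1).$$
Then $D_1(s)=D_v(s)$, by the definition of the $L$-factors through the Langlands classification. Let $A_t(s)$ and $C_t(s)$ be the intertwining operator and the local coefficient for $\pi_t$, and define $R_t(s)$ as in \eqref{defR}.

Both $A_t(s)$ and $C_t(s)$ factor over the roots $\beta$ (\cite{Sh81}). The element $w$ fixes $\tau$ and $\nu$, sends $\theta$ to $-\theta$, and carries the set of these roots to its negative. Hence $\prod_\beta L_{-\beta}(-x_\beta,1)=D_t(-s)$. It follows that $R_t(s)$ is the composite of the operators $R_\beta(x_\beta)$, up to an exponential factor and translation by $w$.

The scalars $C_t(s)$ and $D_t(s)$ are real when $t$ and $s$ are real. To see this, first take $t$ imaginary. Then $\pi_t$ is tempered and fixed by $w$, so $\overline{C_t(s)}=C_t(\bar s)$ and $\overline{D_t(s)}=D_t(\bar s)$ by the conjugation formulas of \cite{Sh81} and \cite{Sh90}. By continuation, $\overline{C_t(s)}=C_{-\bar t}(\bar s)$ for all $t$, and likewise for $D_t$. Both functions are even in $t$, by conjugation with the element $u$ attached to the Hermitian representation $\pi$. This proves the assertion. In particular,
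\begin{equation}\label{real}
\overline{L(s,\pi,r)}=L(\bar s,\pi,r).
\end{equation}

\medskip\noindent\emph{Step 3: the forms on $\pi_t$.}
Let $a_t$ be the standard family on $\pi_t$, scaled so that $a_1$ is the given inner product. If $\pi$ is tempered, the family is constant. By the factorization into operators of rank one, the operator defining $a_t$ is a meromorphic scalar times an operator invertible at $t=0$. After multiplying by a power of $t$, we may thus assume that $a_t$ is holomorphic and nondegenerate at $0$. For every $t\in[0,1]$, the radical of $a_t$ now has only constituents of height greater than $h_0$.

By Lemma \ref{constant} for $H(k)$, we get $\sig(a_0)=\sig(a_1)=1$. The tempered representation $\pi_0$ has exactly one generic summand $\pi_0^{\mathrm{gen}}$, and its other summands have $m=0$. Therefore $a_0$ is positive definite on $\pi_0^{\mathrm{gen}}$.

\medskip\noindent\emph{Step 4: the deformation.}
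On $I(s,\pi_t)$ consider the invariant form
$$
B_{t,s}(f,f')=\int_Ka_t\big((R_t(s)f)(\kappa),f'(\kappa)\big)\,d\kappa .
$$
It is Hermitian for real $t$ and $s$. Indeed, the normalizing factor is real by Step 2, and the adjoint of $A_t(s)$ is the operator attached to $w^{-1}$, which is again $A_t(s)$.

Choose $s_1>0$ such that all the $R_\beta(x_\beta)$ are holomorphic and invertible at $(t,s)=(0,s_1)$ and $(1,s_1)$. Consider the polygonal path
$$
(0,0)\longrightarrow(0,s_1)\longrightarrow(1,s_1)\longrightarrow(1,s_0)
$$
in the $(t,s)$-plane. On each segment, $B_{t,s}$ is the composite of the operators $R_\beta(x_\beta)$ and the operator induced from $a_t$. By Steps 1 and 3, each of them has $\ord^m=0$ at every point. The form is holomorphic and nondegenerate at $(0,0)$ and at the two corners. So Lemma \ref{constant} gives
\begin{equation}\label{end}
\sig(b_0)=\sig(B_{0,0}),\qquad m(V^0)=1,
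\end{equation}
where $b_0$ is the form on the layer $V^0$ of the family $B_{1,s}$ at $s_0$.

The representation $I(0,\pi_0)$ is tempered. Its only generic summand $W$ lies in $I(0,\pi_0^{\mathrm{gen}})$. Since $D_0(0)$ is finite and nonzero, \eqref{defR} shows that $R_0(0)$ preserves the Whittaker functional. Hence $R_0(0)$ is the identity on $W$. By Step 3, $B_{0,0}$ is positive definite on $W$. The other summands have $m=0$, so $\sig(B_{0,0})=m(W)=1$.

Finally, suppose that $R(s)=R_1(s)$ is holomorphic at $s_0$. Then $b_0$ is the form $\pair{R(s_0)\cdot,\cdot}$ modulo its radical. If it took no positive value, it would be negative definite, and $\sig(b_0)=-m(V^0)=-1$. This contradicts \eqref{end}, and Proposition \ref{local} is proved. \qed

\section{Certain Residues of the Eisenstein Series}

We return to the global setting. Let $E(f,s)$ be the Eisenstein series attached to $f\in I(s,\pi)$, and let $A(s)$ be the global intertwining operator defined by $w$. Since $w$ acts trivially on $H$, we have $A(s)=\otimes_vA_v(s)$ for large $\Re(s)$, with no ambiguity of sign.

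We use the following facts of Langlands (\cite[IV.3]{MW95}). At a point $s_0>0$, the series $E$ has a pole if and only if $A$ does, and such a pole is simple. The residues of $E$ are square-integrable, and for some constant $c>0$,
\begin{equation}\label{MS}
\pair{\Res_{s_0}A(s)f,f}=c\,\|\Res_{s_0}E(f,s)\|^2 .
\end{equation}

\subsection{Part (1) of Theorem \ref{main}}
Let $S$ be a finite set of places, containing the archimedean ones, outside which $\pi$ and $\psi$ are unramified. Let $f=\otimes_vf_v$, where $f_v$ is the normalized spherical vector for $v\notin S$. By the Casselman--Shalika formula, the Whittaker coefficient of $E(f,s)$ at the identity is
\begin{equation}\label{whit}
D^S(s)^{-1}\prod_{v\in S}\lambda_v(s)f_v .
\end{equation}
By the Gindikin--Karpelevich formula, $A(s)$ acts outside $S$ by $L^S(s,\pi,r)\xi^S(2s)/D^S(s)$. The functional equation of $E$ then gives Shahidi's identity (\cite{Sh81})
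$$\prod_{v\in S}C_v(s)=\frac{L^S(s,\pi,r)\,\xi^S(2s)}{D^S(-s)}.$$
Combining this with \eqref{defR}, we obtain
\begin{equation}\label{factor}
A(s)f=\frac{D(-s)}{D(s)}\ \bigotimes_{v\in S}R_v(s)f_v\otimes\bigotimes_{v\notin S}f_v .
\end{equation}

\begin{prop}[Part (1) of Theorem \ref{main}]\label{residue}
If $D(-s)/D(s)$ has a pole at $s_0>0$, then so does $E$. The pole of $D(-s)/D(s)$ is simple, and its residue is positive.
\end{prop}

\begin{proof}
By Proposition \ref{local}, each $R_v(s)$ has order at most $0$ at $s_0$. The left side of \eqref{factor} has at most a simple pole. So the pole of $D(-s)/D(s)$ is simple, it is a pole of $A(s)$, and every $R_v(s)$ is holomorphic at $s_0$. By Proposition \ref{local} again, we may choose $f_v$ with $\pair{R_v(s_0)f_v,f_v}>0$ for all $v\in S$. The sign of the residue now follows from \eqref{MS} and \eqref{factor}.
\end{proof}

\begin{prop}\label{reduce}
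Assume that $L(s,\pi,r)$ has neither a zero nor a pole in $[\frac32,\infty)$. Then it is positive there, it is holomorphic at $\frac12$, and $L(\frac12,\pi,r)\geq0$.
\end{prop}

\begin{proof}
By \eqref{real}, the parameters of every local factor are stable under complex conjugation. Hence $L(s,\pi,r)$ is real on the real axis and positive for large $s$. By assumption it stays positive on $[\frac32,\infty)$. Now
$$
\frac{D(-s)}{D(s)}=\frac{L(1-s,\pi,r)}{L(1+s,\pi,r)}\cdot\frac{\xi(1-2s)}{\xi(1+2s)},
$$
and the last quotient has a simple pole with positive residue at $s=\frac12$. Apply Proposition \ref{residue}.
\end{proof}

\subsection{An inequality at the unramified places}
The use of local unitarity to exclude poles of Eisenstein series is due to Kim (\cite{Ki00}). We need it in the following explicit form. For $v\notin S$, let $q_v$ be the order of the residue field, let $c_v\in\widehat H$ be the Satake parameter of $\pi_v$, and put
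$$P_v(x)=\det(1-x\,r(c_v)).$$

\begin{prop}\label{unram}
Let $s_0>0$ and $v\notin S$. Assume that $D_v(s)$ has no pole in $[s_0,\infty)$.
\begin{enumerate}
\item If $E$ has a pole at $s_0$, then $(1-q_v^{2s_0-1})\,P_v(q_v^{s_0-1})\geq0$.
\item If $L^S(1+s_0,\pi,r)=0$, then $(1-q_v^{2s_0-1})\,P_v(q_v^{s_0-1})>0$.
\end{enumerate}
\end{prop}

\begin{proof}
The quantity in question is $D_v(-s_0)^{-1}$. Write $q=q_v$. For an unramified principal series of a split adjoint group, let $z_\alpha$ denote the value of the coroot $\alpha^\vee$ on its parameter. Recall that the spherical constituent is generic if and only if no $z_\alpha$ equals $q^{\pm1}$, and that the principal series is then irreducible (\cite{Li92}, \cite{BM94}). In particular $\pi_v$, and hence $I(s,\pi_v)$, is a full principal series.

For the roots $\alpha$ in $N$, the numbers $z_\alpha$ are $q^{-2s}$ and the eigenvalues of $q^{-s}r(c_v)$. The operator $R_v(s)$ is the product, over these roots, of operators of rank one, each normalized to fix the spherical vector. Such an operator is holomorphic unless $z_\alpha=q$, which our assumption excludes at $s_0$.

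Let $\phi_y$ be the standard basis of Iwahori-fixed vectors, indexed by the Weyl group, and put $\phi^-=\sum_y(-q)^{-\ell(y)}\phi_y$. By \cite[Theorem 3.4]{C80}, the operator of rank one attached to $\alpha$ multiplies $\phi^-$ by $(z_\alpha-q^{-1})/(1-q^{-1}z_\alpha)$. Since $r$ is symplectic, this gives
\begin{equation}\label{st}
R_v(s)\phi^-=q^{-(2+\dim r)s}\,\frac{D_v(s)}{D_v(-s)}\,\phi^- .
\end{equation}

Suppose that $E$ has a pole at $s_0$. The residue of $A(s)$ is nonzero, positive semi-definite, and of the form $R_v(s_0)\otimes A'$, where $A'$ acts at the other places. As $R_v(s_0)$ fixes the spherical vector, $A'$ is positive semi-definite, and hence so is $R_v(s_0)$. Since $D_v(s_0)>0$, assertion (1) follows from \eqref{st}.

Suppose that $L^S(1+s_0,\pi,r)=0$. By \eqref{whit}, $E$ has a pole at $s_0$, and some residue that is spherical at $v$ has a nonzero Whittaker coefficient. Under $G(F_v)$, this residue generates a unitary, hence semisimple, subquotient of $I(s_0,\pi_v)$. Being generated by a spherical vector, that subquotient is the spherical constituent. So the spherical constituent is generic, and no $z_\alpha$ equals $q^{-1}$. Thus $D_v(-s_0)^{-1}\neq0$, and (2) follows from (1).
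\end{proof}

\subsection{Part (2) of Theorem \ref{main}}
Let $\pi_v$ be unramified and tempered. After scaling $\psi$, we may choose $S$ with $v\notin S$. The eigenvalues of $r(c_v)$ lie on the unit circle and come in pairs $a,\bar a$. Hence $P_v(x)\geq0$ for $x>0$, with strict inequality for $x\neq1$.

By Proposition \ref{unram}(1), $E$ has no pole at any $s_0>1$. By Proposition \ref{residue} and the functional equation, $L(s,\pi,r)/L(1+s,\pi,r)$ is holomorphic on $(1,\infty)$. Descending from large $s$ in steps of one, we see that $L(s,\pi,r)$ is holomorphic on $(1,\infty)$.

A zero of $L(s,\pi,r)$ is also a zero of $L^S(s,\pi,r)$, because the local factors do not vanish. For $s_0\geq\frac12$ we have $(1-q_v^{2s_0-1})P_v(q_v^{s_0-1})\leq0$. So Proposition \ref{unram}(2) excludes a zero at $1+s_0$. Part (2) now follows from Proposition \ref{reduce}. \qed

\section{The Exterior Cube $L$-function: the Case of $E_6$}

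In this section $H=\PGL_6$ and $r=\wedge^3$. Every cuspidal representation $\pi$ of $H(\BA)$ is globally generic, but we do not assume that it has a tempered component. We use two known results.
\begin{itemize}
\item[(i)] The Langlands exponents of every $\pi_v$ have absolute value less than $\frac12$ (see \cite{JS81}). Hence $L(s,\pi_v,\wedge^3)$ is a product of tempered factors shifted by less than $\frac32$, and has no pole for $\Re(s)\geq\frac32$.
\item[(ii)] The partial $L$-function $L^S(s,\pi,\wedge^3)$ is holomorphic for $\Re(s)>1$. This is part of the theorem of Ginzburg and Rallis (\cite{GR00}).
\end{itemize}

\begin{prop}[Part (3) of Theorem \ref{main}]
The function $L(s,\pi,\wedge^3)$ is finite and positive on $[\frac32,\infty)$. It is holomorphic at $\frac12$, and $L(\frac12,\pi,\wedge^3)\geq0$.
\end{prop}

\begin{proof}
By (i) and (ii), there is no pole in $[\frac32,\infty)$. In view of Proposition \ref{reduce}, it remains to exclude a zero. Suppose that $L^S(1+s_0,\pi,\wedge^3)=0$ for some $s_0\geq\frac12$. By (i), Proposition \ref{unram}(2) applies at every $v\notin S$. It gives $s_0>\frac12$ and
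$$P_v(q_v^{s_0-1})<0\qquad\text{for all }v\notin S.$$

Since $\pi_v$ is unitary, the eigenvalues of $c_v\in\SL_6(\BC)$ are permuted by $a\mapsto\bar a^{-1}$. Lemma \ref{cube} below therefore shows that $\tr\wedge^3(c_v^n)>0$ for all $v\notin S$ and $n\geq1$. Hence
$$
L^S(s,\pi,\wedge^3)=\exp\Big(\sum_{v\notin S}\sum_{n\geq1}\frac{\tr\wedge^3(c_v^n)}{n\,q_v^{ns}}\Big)
$$
is a Dirichlet series with nonnegative coefficients and first coefficient $1$. By (ii) and Landau's theorem, it converges for $s>1$. Its value at $1+s_0$ is then at least $1$, a contradiction.
\end{proof}

It remains to prove the elementary lemma just used.

\begin{lem}\label{cube}
Let $c=\mathrm{diag}(a_1,\dots,a_6)\in\SL_6(\BC)$, and assume that the multiset $\{a_i\}$ is stable under $a\mapsto\bar a^{-1}$. If $\det(1-x\wedge^3c)<0$ for some $x>0$, then $\tr\wedge^3(c^n)\geq2$ for all $n\geq1$.
\end{lem}

\begin{proof}
Choose an involution $\iota$ of $\{1,\dots,6\}$ with $a_{\iota(i)}=\bar a_i^{-1}$. The eigenvalues of $\wedge^3c$ are the products $a_I=\prod_{i\in I}a_i$ over the subsets $I$ with three elements. Let $I^*$ be the image under $\iota$ of the complement of $I$. Then $I\mapsto I^*$ is an involution, and $a_{I^*}=\bar a_I$ because $\det c=1$.

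A pair $I\neq I^*$ contributes $|1-xa_I|^2$ to the determinant. So there is a subset $I=I^*$ with $1-xa_I<0$, and in particular $a_I>0$. This means that $c$ is conjugate to $\mathrm{diag}(b,\bar b^{-1})$, where $b$ is a diagonal $3\times3$ matrix with $d=\det b>0$. Every power of $c$ has the same shape, so it suffices to treat $n=1$. From the identity $\tr\wedge^2b=d\cdot\tr\,b^{-1}$, we obtain
$$
\tr\wedge^3c=d+d^{-1}+d\,|\tr\,b^{-1}|^2+d^{-1}|\tr\,b|^2\geq2 .
$$
This proves the lemma, and completes the proof of Theorem \ref{main}.
\end{proof}

\end{document}
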